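\documentclass[12pt,reqno]{amsart}

\usepackage{amsmath,amssymb,mathtools}
\usepackage{enumerate}
\usepackage{hyperref}
\hypersetup{hidelinks}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\numberwithin{equation}{section}

\newcommand{\bC}{\mathbb{C}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\T}{\mathsf{T}}
\newcommand{\KMS}{\mathrm{KMS}}
\newcommand{\HW}{\mathrm{HW}}
\newcommand{\Ic}{I_{\mathrm c}}
\newcommand{\Ith}{I_{\mathrm{th}}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\Re}{\operatorname{Re}}
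\renewcommand{\Im}{\operatorname{Im}}
\allowdisplaybreaks[2]

\title[Quantum Capacity of Gaussian Channels]{The Quantum Capacity of Bosonic Gaussian Channels at Low Noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In this paper, we determine the quantum capacity of bosonic Gaussian channels at low noise.
We prove that the Holevo--Werner lower bound is exact for every Gaussian channel from $d$ modes to $d$ modes whose noise matrix has norm less than $1/10$, in units where the vacuum has variance $1/2$.
For one mode we obtain a larger explicit region.
It contains the thermal attenuator at every bath temperature once the loss is small enough, and it gives the capacity $\log(1/(et))$ for Gaussian displacement noise of variance $0<t\leq(\sqrt7-1)/12$.
In the interior of this region we also find the energy-constrained capacity above an explicit photon number.
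As a consequence, the private capacity of a thermal attenuator with small loss is strictly larger than its quantum capacity.
The proof factors the complementary channel through a Gaussian measurement of the output, with a remainder that is only an $L_2$ contraction.
\end{abstract}

\maketitle

\section{Introduction}

Bosonic Gaussian channels \cite{HW01,Hol12} are the standard models of loss, amplification and thermal noise in optical and microwave links.
Their quantum capacity is the largest rate at which they transmit quantum states reliably.
It equals the coherent information optimized over inputs to arbitrarily many uses of the channel \cite{Dev05,WQ18}.
For degradable channels one use suffices \cite{DS05}, and this determines the capacity of the pure-loss channel and of the quantum-limited amplifier \cite{WPG07,WQ18}.
Any amount of thermal noise destroys the degradability of these channels.

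In 1999, Holevo and Werner \cite{HW01} evaluated the coherent information on thermal inputs.
Put $g(x)=(x+1)\log(x+1)-x\log x$.
At large input energy they obtained the rates
\begin{equation}\label{eq:intro}
 \log\frac{\eta}{|1-\eta|}-g(\nu)
 \qquad\text{and}\qquad
 \log\frac1{et}.
\end{equation}
The first belongs to the attenuator or amplifier with gain $\eta$ and bath photon number $\nu$.
The second belongs to random displacements of variance $t$, the noise model of Gottesman, Kitaev and Preskill \cite{GKP01,HP01}.
Upper bounds were found in \cite{PLOB17,SWAT18,RMG18,NAJ19}, and Fanizza, Kianvash and Giovannetti \cite{FKG21} narrowed the gap by means of degradable extensions.
Recently, Mele, Catalano, Fanizza, Giovannetti and Lami \cite{MCFGL26} showed that non-Gaussian inputs beat \eqref{eq:intro} near the noise level at which it vanishes.
Lin \cite{Lin26} obtained further lower and upper bounds for random displacements.
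For the attenuator with loss $\varepsilon=1-\eta$, the upper bound of \cite{MCFGL26} exceeds \eqref{eq:intro} by $O(\varepsilon^2\log(1/\varepsilon))$, and that paper asks whether Gaussian inputs are exactly optimal at small loss.
To our knowledge, no nonzero value of the capacity was known for any $\nu>0$ or $t>0$.

In this paper, we answer this question affirmatively.
We prove that the rates \eqref{eq:intro} are the quantum capacities whenever, respectively,
\begin{equation}\label{eq:intro-region}
 \eta^2\geq|1-\eta|\bigl(\sqrt\nu+\sqrt{\nu+1}\bigr)^2\bigl(1+3|1-\eta|(2\nu+1)\bigr)
 \qquad\text{and}\qquad
 t\leq\frac{\sqrt7-1}{12}.
\end{equation}
When these inequalities are strict, thermal inputs are also optimal under a mean photon number constraint, provided that the allowed number exceeds an explicit threshold.
For any number of modes, we give a closed formula for the capacity of every Gaussian channel whose noise matrix has norm less than $1/10$.
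Some restriction on the noise is necessary by \cite{MCFGL26,Lin26}.
We do not claim that our constants are optimal, and we do not determine the capacity at higher noise.

Degradability can be relaxed to the less noisy orders of Watanabe \cite{Wat12} and of Hirche, Rouz\'e and Stilck Fran\c ca \cite{HRF22}.
Zhu and Wang \cite{ZW26} showed that such an order can be certified by a map that is not positive, and Hirche \cite{Hir26} developed this method further.
These orders compare relative entropies with respect to every reference state.
If the receiver dominates the environment in this sense at all block lengths, then the private and quantum capacities coincide.
We show that these two capacities differ for the thermal attenuators with $\nu>0$ in \eqref{eq:intro-region}, so that neither these orders nor degradable extensions can give our result.
The comparison that we prove holds at all block lengths, but for one Gaussian reference state at a time.

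Our starting point is an idea of Liu, Wan and Wu \cite[Propositions~2.2 and~4.6]{LWW26}.
To prove hypercontractivity, they represent a Gaussian semigroup as a second quantization on the KMS space $L_2(\sigma)$, and they split off a reference semigroup.
The remainder is a Hilbert space contraction which need not be positive.
We factor the complementary channel in the same way, with a noisy Gaussian measurement of the receiver's output as the reference.
Such a remainder does not allow the use of data processing for relative entropy.
The new ingredient is the operator inequality in Lemma~\ref{lem:compression}.
It shows that truncating the receiver's state to its typical part yields an $L_2$ bound on the input, and an $L_2$ bound does pass through the remainder.

The remaining sections are arranged in the following way.
Section 2 fixes the notation for Gaussian states, channels and capacities.
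In Section 3, we prove the comparison of relative entropies.
In Section 4, we apply it to the complementary channel and obtain the multimode capacity formula.
In Section 5, we treat the attenuator, the amplifier and random displacements, including the energy constraint and the private capacity.

\section{Preliminaries}

In this section, we collect the standard facts that we need; see \cite[Chapter~12]{Hol12} for Gaussian systems.
Logarithms are natural, and inner products are antilinear in the first variable.
We write $S(\rho)$ for the von Neumann entropy and $D(\rho\|\sigma)$ for the relative entropy.

\subsection{Gaussian States}
A system of $d$ modes has quadratures $R=(R_1,\dots,R_{2d})$ with
\[
 [R_j,R_k]=i\Omega_{jk},\qquad
 \Omega=\begin{pmatrix}0&I_d\\-I_d&0\end{pmatrix}.
\]
We use the letter $\Omega$ for every system, taking direct sums for composite systems.
The Weyl operators $W(z)=e^{iz\cdot R}$, $z\in\bR^{2d}$, satisfy
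\begin{equation}\label{eq:weyl}
 W(z)W(w)=e^{-\frac i2z^\T\Omega w}W(z+w).
\end{equation}
A covariance matrix is a real symmetric matrix $\Sigma$ with $\Sigma+\frac i2\Omega\geq0$.
The corresponding centered Gaussian state $\sigma$ is given by $\Tr(\sigma W(z))=e^{-\frac12z^\T\Sigma z}$.
It is faithful if and only if $\Sigma+\frac i2\Omega>0$, and then $-\log\sigma$ is a constant plus a quadratic form in $R$.
The thermal state with $N$ photons per mode has $\Sigma=(N+\frac12)I$.
A state $\rho$ has finite energy if its mean photon number is finite.
Its second-moment matrix has entries $\Re\Tr(\rho R_jR_k)$.

By Williamson's theorem, $\Sigma=M^\T(\mathbf m\oplus\mathbf m)M$, where $M$ is symplectic and $\mathbf m$ is diagonal with entries $m_j\geq\frac12$.
We have $S(\sigma)=\sum_jg(m_j-\frac12)$ and $g(x)=1+\int_x^{x+1}\log u\,du$.
Therefore
\begin{equation}\label{eq:entropy}
 S(\sigma)=d+\frac14\int_{-1}^1\log\det\Bigl(\Sigma+\frac{is}2\Omega\Bigr)\,ds.
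\end{equation}

Suppose that $\sigma$ is faithful.
Let $\Sigma_\KMS$ be the matrix obtained from $\Sigma$ by replacing each $m_j$ with $(m_j^2-\frac14)^{1/2}$.
Let $\mu$ be the probability measure $d\mu(s)=\pi^{-1}(1-s^2)^{-1/2}ds$ on $(-1,1)$.
Since $\int(m+\frac s2)^{-1}d\mu(s)=(m^2-\frac14)^{-1/2}$, we have
\begin{equation}\label{eq:arcsine}
 \Sigma_\KMS^{-1}=\int\Bigl(\Sigma+\frac{is}2\Omega\Bigr)^{-1}d\mu(s).
\end{equation}
The KMS inner product is $\langle X,X'\rangle_\sigma=\Tr(\sigma^{1/2}X^*\sigma^{1/2}X')$, and we write $\|X\|_{2,\sigma}$ for its norm.
For any centered Gaussian state put $\widetilde W_\sigma(z)=e^{\frac12z^\T\Sigma z}W(z)$.
In the faithful case,
\begin{equation}\label{eq:kernel}
 \bigl\langle\widetilde W_\sigma(z),\widetilde W_\sigma(w)\bigr\rangle_\sigma=e^{z^\T\Sigma_\KMS w};
\end{equation}
see \cite{FPSU25} and \cite[Section~2.3]{LWW26}.

\subsection{Gaussian Channels and Measurements}\label{subsec:channels}
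Let $A$ and $B$ have $d$ and $d'$ modes.
Up to a displacement, which we omit, a Gaussian channel $\cN$ from $A$ to $B$ is given in the Heisenberg picture by
\begin{equation}\label{eq:channel}
 \cN^*(W(z))=e^{-\frac12z^\T Yz}W(Kz),\qquad z\in\bR^{2d'}.
\end{equation}
Here $K$ is a real $2d\times2d'$ matrix, the noise matrix $Y$ is real and symmetric, and
\begin{equation}\label{eq:cp}
 Y+\frac i2\Delta\geq0,\qquad\text{where }\Delta=\Omega-K^\T\Omega K.
\end{equation}
The channel maps the second-moment matrix $\Sigma$ to $K^\T\Sigma K+Y$.

We need a concrete dilation.
Let $\cF(\bC^r)$ be the symmetric Fock space.
Its exponential vectors $e(\alpha)$ are total and satisfy $\langle e(\alpha),e(\beta)\rangle=e^{\langle\alpha,\beta\rangle}$.
For a contraction $J$, the second quantization $e(\alpha)\mapsto e(J\alpha)$ extends to a contraction.
The unitaries $U(u)=\exp\bigl(i(a^\dagger(u)+a(u))\bigr)$, $u\in\bC^r$, satisfy
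\begin{gather}
 U(u)U(v)=e^{-i\Im\langle u,v\rangle}U(u+v),\label{eq:U}\\
 \langle e(\alpha),U(u)e(\beta)\rangle
 =\exp\Bigl(\langle\alpha,\beta\rangle-\tfrac12|u|^2+i\langle\alpha,u\rangle+i\langle u,\beta\rangle\Bigr).\label{eq:Uexp}
\end{gather}
Put $L=(Y+\frac i2\Delta)^{1/2}$.
The unitaries $W(Kz)\otimes U(Lz)$ obey \eqref{eq:weyl}.
By the Stone--von Neumann theorem, there is a Hilbert space $\cK$ and an identification
\begin{equation}\label{eq:dilation}
 \cH_A\otimes\cF(\bC^{2d'})=\cH_B\otimes\cK,\qquad W(Kz)\otimes U(Lz)=W(z)\otimes1_\cK.
\end{equation}
The isometry $Vv=v\otimes e(0)$ then satisfies $\cN(\rho)=\Tr_\cK(V\rho V^*)$.

For a positive operator-valued measure (POVM) $\Lambda$ on $\bR^r$, we write $\Lambda(h)=\int h(y)\Lambda(dy)$.
This is a unital completely positive map on bounded Borel functions.

\begin{lemma}\label{lem:povm}
Let $w(z)$, $z\in\bR^r$, be a strongly continuous family of unitaries satisfying \eqref{eq:weyl} with a real antisymmetric matrix $\Omega'$ in place of $\Omega$.
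Let $\Gamma$ be real and symmetric with $\Gamma-\frac i2\Omega'\geq0$.
Then there is a unique POVM $\Lambda$ on $\bR^r$ such that
\[
 \int e^{iz\cdot y}\Lambda(dy)=e^{-\frac12z^\T\Gamma z}w(z).
\]
\end{lemma}
\begin{proof}
Put $L'=(\Gamma-\frac i2\Omega')^{1/2}$.
By \eqref{eq:U}, the map $z\mapsto w(z)\otimes U(L'z)$ is a strongly continuous unitary representation of $\bR^r$.
Compress its spectral measure to the vacuum of the second factor.
Uniqueness holds because a finite measure is determined by its Fourier transform.
\end{proof}

For a covariance matrix $\Gamma$ on $B$, let $\Lambda_\Gamma$ be the POVM obtained with $w=W$.
The choice $\Gamma=I/2$ is heterodyne detection.
We write $\gamma_C$ for the centered Gaussian probability measure with covariance $C\geq0$.
In the centered Gaussian state with covariance matrix $\Sigma_B$, the outcome of $\Lambda_\Gamma$ has law $\gamma_{\Sigma_B+\Gamma}$.

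\subsection{Capacities}
Let $\cN^c$ be a complementary channel of the Gaussian channel $\cN$.
The coherent information of a state of finite energy is
\[
 \Ic(\rho,\cN)=S(\cN(\rho))-S(\cN^c(\rho)).
\]
We denote the quantum and private capacities by $Q(\cN)$ and $P(\cN)$.
If the mean input photon number per use is at most $N$, we write $Q(\cN,N)$ and $P(\cN,N)$.
Wilde and Qi \cite{WQ18} proved that
\begin{equation}\label{eq:QN}
 Q(\cN,N)=\sup_{n\geq1}\ \sup_\rho\ \frac1n\Ic(\rho,\cN^{\otimes n}),
\end{equation}
where $\rho$ has total mean photon number at most $nN$.
Similarly,
\begin{equation}\label{eq:Q}
 Q(\cN)=\sup_{n\geq1}\ \sup_\rho\ \frac1n\Ic(\rho,\cN^{\otimes n}),
\end{equation}
where $\rho$ may range either over states of finite energy or over states supported on finitely many Fock levels.
Indeed, \eqref{eq:QN} gives achievability for the larger class.
Conversely, a large photon number cutoff after the encoder of a given code changes its error arbitrarily little.
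The usual weak converse then gives the upper bound with the smaller class.
It uses the continuity bound for conditional entropy \cite{Win16}, which depends only on the dimension of the reference system.

\section{Comparison of Relative Entropies}

In this section, we compare two Gaussian channels with a common input, at a fixed Gaussian reference state.
Let $\cN$ be the channel \eqref{eq:channel}, and let $\cM$ be a Gaussian channel from $A$ to a system $E$, with matrices $K_E$ and $Y_E$.
Let $\sigma$ be a centered Gaussian state on $A$ with covariance matrix $\Sigma$.
We assume that $\sigma_B=\cN(\sigma)$ and $\sigma_E=\cM(\sigma)$ are faithful, and we denote their covariance matrices by $\Sigma_B$ and $\Sigma_E$.
Fix a covariance matrix $\Gamma$ on $B$ and put
\begin{equation}\label{eq:C}
 C=\Sigma_B+\Gamma+2Y=K^\T\Sigma K+3Y+\Gamma.
\end{equation}

\begin{theorem}\label{thm:comparison}
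Suppose that
\begin{equation}\label{eq:criterion}
 K_E\,\Sigma_{E,\KMS}^{-1}\,K_E^\T\leq KC^{-1}K^\T.
\end{equation}
Then, for every $n\geq1$ and every state $\rho$ of finite energy on $n$ copies of $A$,
\begin{equation}\label{eq:comparison}
 D\bigl(\cM^{\otimes n}(\rho)\,\big\|\,\sigma_E^{\otimes n}\bigr)
 \leq D\bigl(\cN^{\otimes n}(\rho)\,\big\|\,\sigma_B^{\otimes n}\bigr).
\end{equation}
\end{theorem}

The reference map in the proof is
\begin{equation}\label{eq:Theta}
 \Theta(h)=\cN^*\bigl(\Lambda_\Gamma(\gamma_{2Y}*h)\bigr).
\end{equation}
It is a POVM on the input: apply $\cN$, measure $\Lambda_\Gamma$, and add Gaussian noise of covariance $2Y$ to the outcome.
In the state $\sigma$ its outcome has law $\gamma_C$.
Lemma~\ref{lem:factor} factors $\cM^*$ through $\Theta$, and Lemma~\ref{lem:compression} bounds $\Theta$ by an observable of $B$ inside the dilation.
Together they give the estimate in Lemma~\ref{lem:oneshot}, which we then apply to typical projections.

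A trigonometric polynomial will mean a finite linear combination of the functions $h_z(y)=e^{iz\cdot y}$, $z\in\bR^{2d'}$.
The first lemma adapts the factorization in \cite[Proposition~4.6]{LWW26}.

\begin{lemma}\label{lem:factor}
Assume \eqref{eq:criterion}.
For every finite linear combination $X$ of Weyl operators on $E$, there is a trigonometric polynomial $h$ such that
\[
 \cM^*(X)=\Theta(h),\qquad\|h\|_{L_2(\gamma_C)}\leq\|X\|_{2,\sigma_E}.
\]
\end{lemma}
\begin{proof}
By \eqref{eq:criterion}, there is a real contraction $J$ with $K_E\Sigma_{E,\KMS}^{-1/2}=KC^{-1/2}J$.
Put $\widetilde h_z=e^{\frac12z^\T Cz}h_z$.
Equations \eqref{eq:channel}, \eqref{eq:C} and \eqref{eq:Theta} give
\[
 \Theta(\widetilde h_z)=\widetilde W_\sigma(Kz),\qquad
 \cM^*\bigl(\widetilde W_{\sigma_E}(w)\bigr)=\widetilde W_\sigma(K_Ew),\qquad
 \langle\widetilde h_z,\widetilde h_{z'}\rangle_{L_2(\gamma_C)}=e^{z^\T Cz'}.
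\]
Write $X=\sum_jc_j\widetilde W_{\sigma_E}(w_j)$, and set
\[
 \alpha_j=\Sigma_{E,\KMS}^{1/2}w_j,\qquad z_j=C^{-1/2}J\alpha_j,\qquad h=\sum_jc_j\widetilde h_{z_j}.
\]
Then $Kz_j=K_Ew_j$, so $\Theta(h)=\cM^*(X)$.
Since the second quantization of $J$ is a contraction, \eqref{eq:kernel} yields
\[
 \|h\|_{L_2(\gamma_C)}=\Bigl\|\sum_jc_je(J\alpha_j)\Bigr\|
 \leq\Bigl\|\sum_jc_je(\alpha_j)\Bigr\|=\|X\|_{2,\sigma_E}.\qedhere
\]
\end{proof}

The next lemma holds for every Gaussian channel and involves no reference state.
Its proof is a heat flow interpolation, of the kind used for classical hypercontractivity in \cite{Nev76,BBG12}.
We carry it out on exponential vectors, as is customary in quantum stochastic calculus \cite{HuP84}.

\begin{lemma}\label{lem:compression}
Let $\varphi$ be a smooth, strictly positive function on $\bR^{2d'}$ which is periodic in each coordinate.
Then, on $\cH_B\otimes\cK$,
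\begin{equation}\label{eq:compression}
 V\,\Theta(\varphi)\,V^*\leq\Lambda_\Gamma\Bigl(\sqrt{\gamma_{2Y}*\varphi^2}\Bigr)\otimes1_\cK.
\end{equation}
\end{lemma}
\begin{proof}
We interpolate the measurement, the test vector and the function, with a common parameter $\tau\in[0,1]$.

The unitaries $W(Kz)\otimes U(\sqrt\tau Lz)$ satisfy \eqref{eq:weyl} with the matrix $\Omega_\tau=\Omega-(1-\tau)\Delta$.
Put $\Gamma_\tau=\Gamma+3(1-\tau)Y$.
By \eqref{eq:cp},
\[
 \Gamma_\tau-\frac i2\Omega_\tau=\Bigl(\Gamma-\frac i2\Omega\Bigr)+(1-\tau)\Bigl(3Y+\frac i2\Delta\Bigr)\geq0.
\]
Hence Lemma~\ref{lem:povm} gives a POVM $\Phi_\tau$, acting on $\cH_A\otimes\cF(\bC^{2d'})$, with
\[
 \Phi_\tau(h_z)=e^{-\frac12z^\T\Gamma_\tau z}\,W(Kz)\otimes U(\sqrt\tau Lz).
\]
Comparing Fourier transforms and using \eqref{eq:dilation}, we find
\begin{equation}\label{eq:endpoints}
 \Phi_0(h)=\Theta(h)\otimes1_{\cF},\qquad\Phi_1(h)=\Lambda_\Gamma(h)\otimes1_\cK.
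\end{equation}

Both sides of \eqref{eq:compression} are bounded.
It is therefore enough to test it on finite sums $\psi=\sum_jv_j\otimes e(\alpha_j)$, with $v_j\in\cH_A$ and $\alpha_j\in\bC^{2d'}$.
For $1\leq l\leq2d'$, put
\[
 \psi_\tau=\sum_jv_j\otimes e(\sqrt\tau\alpha_j),\qquad
 \psi_\tau^l=\sum_j(\alpha_j)_l\,v_j\otimes e(\sqrt\tau\alpha_j).
\]
Then $\psi_1=\psi$ and $\psi_0=V^*\psi\otimes e(0)$.
Since $|Lz|^2=z^\T Yz$ for real $z$, formula \eqref{eq:Uexp} gives
\begin{equation}\label{eq:element}
 \langle\psi_\tau,\Phi_\tau(h_z)\psi_\tau\rangle
 =\sum_{j,k}\langle v_j,W(Kz)v_k\rangle
 \exp\Bigl(-\tfrac12z^\T(\Gamma+3Y)z+\tau\kappa_{jk}(z)\Bigr),
\end{equation}
where
\[
 \kappa_{jk}(z)=z^\T Yz+\langle\alpha_j,\alpha_k\rangle+i\langle\alpha_j,Lz\rangle+i\langle Lz,\alpha_k\rangle.
\]
Introduce the differential operators
\[
 \cA=\sum_{r,r'}Y_{rr'}\partial_r\partial_{r'},\qquad
 \nabla_l=\sum_rL_{lr}\partial_r,\qquad
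 \overline\nabla_l=\sum_r\overline{L_{lr}}\,\partial_r.
\]
They multiply $h_z$ by $-z^\T Yz$, $i(Lz)_l$ and $i\overline{(Lz)_l}$, respectively.
Differentiating \eqref{eq:element}, we obtain for $h=h_z$ that
\begin{equation}\label{eq:derivative}
\begin{aligned}
 \frac d{d\tau}\langle\psi_\tau,\Phi_\tau(h)\psi_\tau\rangle
 ={}&-\langle\psi_\tau,\Phi_\tau(\cA h)\psi_\tau\rangle
 +\sum_l\langle\psi_\tau^l,\Phi_\tau(h)\psi_\tau^l\rangle\\
 &+\sum_l\Bigl(\langle\psi_\tau^l,\Phi_\tau(\nabla_lh)\psi_\tau\rangle
 +\langle\psi_\tau,\Phi_\tau(\overline\nabla_lh)\psi_\tau^l\rangle\Bigr).
\end{aligned}
\end{equation}

Now let $\varphi_\tau=(\gamma_{2\tau Y}*\varphi^2)^{1/2}$.
From $\partial_\tau(\varphi_\tau^2)=\cA(\varphi_\tau^2)$ and the fact that $\varphi_\tau$ is real, we get
\begin{equation}\label{eq:pde}
 \partial_\tau\varphi_\tau=\cA\varphi_\tau+\sum_l\frac{|\nabla_l\varphi_\tau|^2}{\varphi_\tau}.
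\end{equation}
The function $\varphi_\tau(y)$ is smooth in $(\tau,y)$ and periodic in $y$.
Its Fourier coefficients and their $\tau$-derivatives thus decay faster than any power, uniformly in $\tau$.
Each summand in \eqref{eq:element} is bounded uniformly in $(\tau,z)$, and $\kappa_{jk}$ is a polynomial.
We may therefore differentiate the Fourier expansion of $\langle\psi_\tau,\Phi_\tau(\varphi_\tau)\psi_\tau\rangle$ term by term.
The terms containing $\cA$ in \eqref{eq:derivative} and \eqref{eq:pde} cancel, and we are left with
\[
 \frac d{d\tau}\langle\psi_\tau,\Phi_\tau(\varphi_\tau)\psi_\tau\rangle
 =\sum_l\left\langle\begin{pmatrix}\psi_\tau^l\\ \psi_\tau\end{pmatrix},
 \Phi_\tau\begin{pmatrix}\varphi_\tau&\nabla_l\varphi_\tau\\[2pt]
 \overline{\nabla_l\varphi_\tau}&|\nabla_l\varphi_\tau|^2/\varphi_\tau\end{pmatrix}
 \begin{pmatrix}\psi_\tau^l\\ \psi_\tau\end{pmatrix}\right\rangle,
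\]
where $\Phi_\tau$ acts entrywise.
The $2\times2$ matrix of functions is positive semidefinite at every point, and $\Phi_\tau$ is completely positive.
So the derivative is nonnegative.
By \eqref{eq:endpoints}, the inequality between $\tau=0$ and $\tau=1$ reads
\[
 \langle V^*\psi,\Theta(\varphi)V^*\psi\rangle\leq\langle\psi,(\Lambda_\Gamma(\varphi_1)\otimes1_\cK)\psi\rangle,
\]
which is \eqref{eq:compression}.
\end{proof}

\begin{lemma}\label{lem:oneshot}
Assume \eqref{eq:criterion}.
Let $\omega\geq0$ be an operator on $\cH_B\otimes\cK$ with $\Tr\omega\leq1$ and $\Tr_\cK\omega\leq\lambda\sigma_B$.
Then every bounded self-adjoint operator $X$ on $\cH_E$ satisfies
\begin{equation}\label{eq:oneshot}
 \bigl|\Tr\bigl(\cM(V^*\omega V)X\bigr)\bigr|^2\leq\lambda\Tr(\sigma_EX^2).
\end{equation}
\end{lemma}
\begin{proof}
Write $\rho'=V^*\omega V$ and $\omega_B=\Tr_\cK\omega$.
Let $h$ be a trigonometric polynomial with rational frequencies.
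For $\varepsilon>0$, Lemma~\ref{lem:compression} applies to $\varphi=(|h|^2+\varepsilon)^{1/2}$.
We use, in order, the positivity of $\Theta$, that lemma, the Cauchy--Schwarz inequality, and the bound on $\omega_B$:
\begin{align*}
 \bigl|\Tr(\rho'\Theta(h))\bigr|^2
 &\leq\bigl(\Tr(\omega V\Theta(\varphi)V^*)\bigr)^2
 \leq\Bigl(\Tr\Bigl(\omega_B\Lambda_\Gamma\bigl(\sqrt{\gamma_{2Y}*\varphi^2}\bigr)\Bigr)\Bigr)^2\\
 &\leq\Tr\bigl(\omega_B\Lambda_\Gamma(\gamma_{2Y}*\varphi^2)\bigr)
 \leq\lambda\int\varphi^2\,d\gamma_C.
\end{align*}
Letting $\varepsilon\downarrow0$ gives $|\Tr(\rho'\Theta(h))|^2\leq\lambda\|h\|_{L_2(\gamma_C)}^2$.
Both sides are continuous in the frequencies, so this holds for every trigonometric polynomial.

Let $X$ be a self-adjoint element of the linear span of the Weyl operators on $E$.
Lemma~\ref{lem:factor} and the Cauchy--Schwarz inequality for the trace give
\[
 \bigl|\Tr(\cM(\rho')X)\bigr|^2\leq\lambda\Tr\bigl(\sigma_E^{1/2}X\sigma_E^{1/2}X\bigr)\leq\lambda\Tr(\sigma_EX^2).
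\]
This span is a strongly dense $*$-algebra.
By Kaplansky's density theorem, every bounded self-adjoint operator is the strong limit of a bounded net of its self-adjoint elements.
Both sides of \eqref{eq:oneshot} converge along such a net.
\end{proof}

The last step uses the pairs of typical projections from the proof of the quantum Stein lemma in \cite{BSS03}.

\begin{proof}[Proof of Theorem~\ref{thm:comparison}]
Tensor powers replace all the matrices in \eqref{eq:criterion} by direct sums, so they preserve the hypothesis.
Hence it suffices to treat $n=1$, and we may apply Lemma~\ref{lem:oneshot} to $k$ copies, with the isometry $V_k=V^{\otimes k}$.

Put $\rho_B=\cN(\rho)$, $S_B=S(\rho_B)$ and $c_B=-\Tr(\rho_B\log\sigma_B)$.
These numbers are finite because $\rho_B$ has finite energy, and $D_B:=D(\rho_B\|\sigma_B)=c_B-S_B$.
Fix $\delta>0$.
Let $\Pi_B$ and $\Pi_B'$ be the spectral projections of $\rho_B^{\otimes k}$ and $\sigma_B^{\otimes k}$ for the intervals
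\[
 \bigl[e^{-k(S_B+\delta)},e^{-k(S_B-\delta)}\bigr]\qquad\text{and}\qquad\bigl[e^{-k(c_B+\delta)},e^{-k(c_B-\delta)}\bigr],
\]
respectively.
By the weak law of large numbers, the probabilities of both projections in the state $\rho_B^{\otimes k}$ tend to one as $k\to\infty$.
Define $\rho_E$, $S_E$, $c_E$, $D_E$, $\Pi_E$ and $\Pi_E'$ in the same way for $\cM$.

Set
\[
 \omega=(\Pi_B'\Pi_B\otimes1)\,V_k\rho^{\otimes k}V_k^*\,(\Pi_B\Pi_B'\otimes1),\qquad X=\Pi_E'\Pi_E\Pi_E'.
\]
Then $\Tr\omega\leq1$, and the marginal of $\omega$ on the $k$ copies of $B$ is
\[
 \Pi_B'\Pi_B\rho_B^{\otimes k}\Pi_B\Pi_B'\leq e^{-k(S_B-\delta)}\Pi_B'\leq e^{k(D_B+2\delta)}\sigma_B^{\otimes k}.
\]
Since $0\leq X\leq1$ and $\Tr\Pi_E\leq e^{k(S_E+\delta)}$, we also have
\[
 \Tr(\sigma_E^{\otimes k}X^2)\leq\Tr(\sigma_E^{\otimes k}X)\leq e^{-k(c_E-\delta)}\Tr\Pi_E\leq e^{-k(D_E-2\delta)}.
\]

Recall that $\|\xi-\Pi\xi\Pi\|_1\leq2(1-\Tr(\xi\Pi))^{1/2}$ for a state $\xi$ and a projection $\Pi$.
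Two applications of this bound give $\|\omega-V_k\rho^{\otimes k}V_k^*\|_1\to0$, and hence $\|V_k^*\omega V_k-\rho^{\otimes k}\|_1\to0$.
Likewise $\Tr(\rho_E^{\otimes k}X)\to1$.
Thus Lemma~\ref{lem:oneshot} yields
\[
 1-o(1)=\bigl|\Tr\bigl(\cM^{\otimes k}(V_k^*\omega V_k)X\bigr)\bigr|^2\leq e^{k(D_B-D_E+4\delta)}.
\]
It follows that $D_E\leq D_B+4\delta$ for every $\delta>0$.
\end{proof}

\section{The Quantum Capacity at Low Noise}

In this section, $\cN$ is a Gaussian channel \eqref{eq:channel} from $d$ modes to $d$ modes.
For invertible $K$, we define its Holevo--Werner rate by
\begin{equation}\label{eq:QHW}
 Q_\HW(K,Y)=\log|\det K|-d-\frac14\int_{-1}^1\log\det\Bigl(Y+\frac{is}2\Delta\Bigr)\,ds,
\end{equation}
where the value $+\infty$ is allowed.
We write $\Omega_K=K^\T\Omega K$, and $\|Y\|$ is the operator norm.

\begin{theorem}\label{thm:capacity}
Suppose that one of the following holds:
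\begin{enumerate}[(i)]
\item $\|Y\|<1/10$;
\item $Y>0$, and there is a covariance matrix $\Gamma$ with
\begin{equation}\label{eq:lownoise}
 \Omega_KY^{-1}\Omega_K^\T>8(3Y+\Gamma).
\end{equation}
\end{enumerate}
Then $K$ is invertible and $Q(\cN)=Q_\HW(K,Y)$.
\end{theorem}

We apply Theorem~\ref{thm:comparison} with $\cM=\cN^c$.
Lemma~\ref{lem:complement} computes the left side of \eqref{eq:criterion} in this case.
Proposition~\ref{prop:optimal} turns the comparison into a bound on the coherent information.

We first describe the complementary channel.
Identify $\cF(\bC^{2d})$ with a system of $2d$ modes, so that
\[
 U(Lz)=W(\widetilde Lz),\qquad
 \widetilde L=\sqrt2\begin{pmatrix}\Re L\\ \Im L\end{pmatrix},\qquad
 \widetilde L^\T\widetilde L=2Y,\qquad\widetilde L^\T\Omega\widetilde L=\Delta.
\]
The real $6d\times2d$ matrix $M_B=\binom{K}{\widetilde L}$ satisfies $M_B^\T\Omega M_B=\Omega$.
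Complete it to a symplectic matrix $M=(M_B\ M_E)$.
The operators $W(M_Ew)$, $w\in\bR^{4d}$, are the Weyl operators of a system $E$ of $2d$ modes on the space $\cK$ in \eqref{eq:dilation}.
Thus $(\cN^c)^*(W(w))=V^*W(M_Ew)V$ defines a Gaussian channel.
Its matrix $K_E$ consists of the first $2d$ rows of $M_E$, and
\[
 \Sigma_E=M_E^\T\bigl(\Sigma\oplus\tfrac12I\bigr)M_E.
\]

\begin{lemma}\label{lem:complement}
Suppose that $Y+\frac i2\Delta>0$ and that $\sigma$ is faithful.
For $-1\leq s\leq1$, put
\begin{equation}\label{eq:Ts}
 T_s=\frac{1-s^2}4\,\Omega K\Bigl(Y-\frac{is}2\Delta\Bigr)^{-1}K^\T\Omega^\T.
\end{equation}
Then $\sigma_B$ and $\sigma_E$ are faithful, and
\begin{align}
 K_E\,\Sigma_{E,\KMS}^{-1}\,K_E^\T&=\int\Bigl(\Sigma+\frac{is}2\Omega+T_s\Bigr)^{-1}d\mu(s),\label{eq:fisher}\\
 \det\Bigl(\Sigma_E+\frac{is}2\Omega\Bigr)&=\det\Bigl(Y-\frac{is}2\Delta\Bigr)\det\Bigl(\Sigma+\frac{is}2\Omega+T_s\Bigr).\label{eq:det}
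\end{align}
\end{lemma}
\begin{proof}
Let $|s|<1$, and put
\[
 G_A=\Sigma+\frac{is}2\Omega,\qquad G=G_A\oplus\tfrac12(I+is\Omega)>0,\qquad Z=\Omega M_B.
\]
Then $\Sigma_E+\frac{is}2\Omega=M_E^\T GM_E$.
Using $(I+is\Omega)^{-1}=(1-s^2)^{-1}(I-is\Omega)$, we find
\begin{equation}\label{eq:ZGZ}
 Z^\T G^{-1}Z=K^\T\Omega^\T G_A^{-1}\Omega K+\frac4{1-s^2}\Bigl(Y-\frac{is}2\Delta\Bigr).
\end{equation}
Since $M_E^\T Z=0$, the ranges of $G^{1/2}M_E$ and $G^{-1/2}Z$ are orthogonal complements in $\bC^{6d}$.
Their orthogonal projections add up to the identity, which means that
\[
 M_E(M_E^\T GM_E)^{-1}M_E^\T=G^{-1}-G^{-1}Z(Z^\T G^{-1}Z)^{-1}Z^\T G^{-1}.
\]
Take the upper left $2d\times2d$ block.
By \eqref{eq:ZGZ} and the Woodbury identity,
\begin{align*}
 K_E\Bigl(\Sigma_E+\frac{is}2\Omega\Bigr)^{-1}K_E^\T
 &=G_A^{-1}-G_A^{-1}\Omega K(Z^\T G^{-1}Z)^{-1}K^\T\Omega^\T G_A^{-1}\\
 &=(G_A+T_s)^{-1}.
\end{align*}

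Next, $M^{-1}=\Omega^\T M^\T\Omega$ and $|\det M|=1$.
So the upper left block of $(M^\T GM)^{-1}$ is $\Omega^\T Z^\T G^{-1}Z\Omega$.
Jacobi's identity for complementary minors gives
\[
 \det(M_E^\T GM_E)=\det G\,\det(Z^\T G^{-1}Z),\qquad
 \det G=\Bigl(\frac{1-s^2}4\Bigr)^{2d}\det G_A.
\]
Inserting \eqref{eq:ZGZ} and using $\det(I+XX')=\det(I+X'X)$, we obtain \eqref{eq:det}.
It extends to $s=\pm1$ by continuity.

At $s=1$ the right side of \eqref{eq:det} is positive, so $\sigma_E$ is faithful.
Formula \eqref{eq:fisher} now follows by integrating the block identity above and using \eqref{eq:arcsine}.
Finally, $\sigma_B$ is faithful because $\Sigma_B+\frac i2\Omega=K^\T(\Sigma+\frac i2\Omega)K+Y+\frac i2\Delta>0$.
\end{proof}

For a state $\rho$ of finite energy on $n$ copies of $A$, let $\overline\Sigma(\rho)$ be the average of the second-moment matrices of its $n$ marginals.

\begin{proposition}\label{prop:optimal}
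Under the assumptions of Lemma~\ref{lem:complement}, suppose that \eqref{eq:criterion} holds for $\cM=\cN^c$ and some covariance matrix $\Gamma$.
Then, for every $n\geq1$,
\[
 \Ic(\rho,\cN^{\otimes n})\leq n\,\Ic(\sigma,\cN)\qquad\text{whenever }\overline\Sigma(\rho)\leq\Sigma.
\]
\end{proposition}
\begin{proof}
Let $\rho$ be any state of finite energy, with outputs $\rho_B$ and $\rho_E$.
Each of $\log\sigma_B$ and $\log\sigma_E$ is a constant plus a quadratic form.
Hence there is a real symmetric matrix $H$, independent of $n$ and $\rho$, such that
\[
 -\Tr(\rho_B\log\sigma_B^{\otimes n})+\Tr(\rho_E\log\sigma_E^{\otimes n})
 =n\,\Ic(\sigma,\cN)+n\Tr\bigl(H(\overline\Sigma(\rho)-\Sigma)\bigr).
\]
The constant is identified by taking $\rho=\sigma^{\otimes n}$.
The left side equals
\[
 \Ic(\rho,\cN^{\otimes n})+D(\rho_B\|\sigma_B^{\otimes n})-D(\rho_E\|\sigma_E^{\otimes n}).
\]
Theorem~\ref{thm:comparison} therefore gives
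\begin{equation}\label{eq:tangent}
 \frac1n\Ic(\rho,\cN^{\otimes n})\leq\Ic(\sigma,\cN)+\Tr\bigl(H(\overline\Sigma(\rho)-\Sigma)\bigr).
\end{equation}

It remains to show that $H\geq0$.
For $v\in\bR^{2d}$, apply \eqref{eq:tangent} with $n=1$ to the Gaussian state with covariance matrix $\Sigma+rvv^\T$.
The left side is at least $-S(\rho_E)$, and $S(\rho_E)=O(\log r)$ as $r\to\infty$ by \eqref{eq:entropy}.
The right side is $\Ic(\sigma,\cN)+r\,v^\T Hv$.
Hence $v^\T Hv\geq0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:capacity}]
First assume (ii) together with $Y+\frac i2\Delta>0$.
By \eqref{eq:lownoise}, the matrix $\Omega_K$ is invertible, and so is $K$.
Let $\sigma_m$ be the thermal state with covariance matrix $mI$.
The matrices $T_s$ are bounded on $[-1,1]$, and $\mu$ is symmetric.
Thus \eqref{eq:fisher} and \eqref{eq:C} give, as $m\to\infty$,
\begin{align*}
 K_E\,\Sigma_{E,\KMS}^{-1}\,K_E^\T&=m^{-1}I-m^{-2}\int T_s\,d\mu(s)+O(m^{-3}),\\
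 KC^{-1}K^\T&=m^{-1}I-m^{-2}K^{-\T}(3Y+\Gamma)K^{-1}+O(m^{-3}).
\end{align*}
By operator convexity of the inverse, the average of $(Y\pm\frac{is}2\Delta)^{-1}$ over the two signs is at least $Y^{-1}$.
Since $\int(1-s^2)\,d\mu(s)=\frac12$, we obtain from \eqref{eq:lownoise} that
\[
 K^\T\Bigl(\int T_s\,d\mu(s)\Bigr)K\geq\frac18\,\Omega_KY^{-1}\Omega_K^\T>3Y+\Gamma.
\]
So \eqref{eq:criterion} holds for all large $m$.

By \eqref{eq:entropy} and \eqref{eq:det},
\begin{equation}\label{eq:limit}
\begin{aligned}
 \Ic(\sigma_m,\cN)
 &=-d+\frac14\int_{-1}^1\log
 \frac{\det(mK^\T K+Y+\frac{is}2\Omega)}{\det(Y-\frac{is}2\Delta)\det(mI+\frac{is}2\Omega+T_s)}\,ds\\
 &\longrightarrow Q_\HW(K,Y).
\end{aligned}
\end{equation}
This limit uses only the invertibility of $K$ and of $Y+\frac i2\Delta$.
It proves $Q(\cN)\geq Q_\HW(K,Y)$.
Conversely, fix $n$ and a state $\rho$ of finite energy.
Then $\overline\Sigma(\rho)\leq mI$ for all large $m$.
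Proposition~\ref{prop:optimal} and \eqref{eq:limit} give
\begin{equation}\label{eq:allrho}
 \Ic(\rho,\cN^{\otimes n})\leq n\,Q_\HW(K,Y),
\end{equation}
and \eqref{eq:Q} proves the theorem in this case.

In general, let $\cN_\varepsilon$ have the matrices $K$ and $Y_\varepsilon=Y+\varepsilon I$.
It is $\cN$ followed by random displacements of variance $\varepsilon$, and $Y_\varepsilon+\frac i2\Delta>0$.
We claim that it satisfies \eqref{eq:lownoise} for small $\varepsilon>0$.
Under (ii) this follows by continuity.
Under (i), take $\Gamma=I/2$ and $\varepsilon$ so small that $y=\|Y_\varepsilon\|<1/10$.
By \eqref{eq:cp} we have $\|\Delta\|\leq2y$, so the singular values of $\Omega_K=\Omega-\Delta$ are at least $1-2y$.
Therefore
\[
 \Omega_KY_\varepsilon^{-1}\Omega_K^\T-8(3Y_\varepsilon+\Gamma)
 \geq\Bigl(\frac{(1-2y)^2}y-24y-4\Bigr)I=\frac{(1-10y)(1+2y)}y\,I>0.
\]

The first part now applies to $\cN_\varepsilon$.
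By monotone convergence, $Q_\HW(K,Y_\varepsilon)$ increases to $Q_\HW(K,Y)$ as $\varepsilon\downarrow0$.
Since $Q(\cN)\geq Q(\cN_\varepsilon)$, this gives the lower bound.
For the upper bound, let $\rho$ be supported on finitely many Fock levels.
It has a purification with a finite-dimensional reference, and the joint outputs converge in trace norm as $\varepsilon\downarrow0$.
Continuity of conditional entropy \cite{Win16} gives $\Ic(\rho,\cN_\varepsilon^{\otimes n})\to\Ic(\rho,\cN^{\otimes n})$.
Hence \eqref{eq:allrho} holds for these states, and \eqref{eq:Q} finishes the proof.
\end{proof}

\begin{remark}
Each of the conditions (i) and (ii) is preserved by tensor products, and \eqref{eq:QHW} is additive.
So the quantum capacity is additive on each of these two classes of channels.
\end{remark}

\section{Phase-Insensitive Channels}

In this section, we evaluate \eqref{eq:criterion} exactly for the one-mode channels
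\begin{equation}\label{eq:onemode}
 K=\sqrt\eta\,I_2,\qquad Y=\frac{p+q}2I_2,\qquad p-q=1-\eta,\qquad\eta,p,q>0.
\end{equation}
The eigenvalues of $Y+\frac i2\Delta$ are $p$ and $q$.
For $\nu>0$ and $t>0$, the three standard families are
\begin{align*}
 &\text{thermal attenuator, }\eta<1:&p&=(1-\eta)(\nu+1),&q&=(1-\eta)\nu;\\
 &\text{thermal amplifier, }\eta>1:&p&=(\eta-1)\nu,&q&=(\eta-1)(\nu+1);\\
 &\text{random displacements, }\eta=1:&p&=t,&q&=t.
\end{align*}
Formula \eqref{eq:QHW} becomes
\[
 Q_\HW=\log\eta-1-\int_0^1\log\bigl(p(1-x)+qx\bigr)\,dx,
\]
which gives the rates \eqref{eq:intro}.
The coherent information of the thermal state with $N$ photons is \cite{HW01}
\begin{equation}\label{eq:Ith}
 \Ith(N)=g(\eta N+q)-g(N_+)-g(N_-),
\end{equation}
where
\[
 2N_\pm+1=\sqrt{\bigl(q+1-(1-\eta)N\bigr)^2+4pN}\pm\bigl((1-\eta)N-q\bigr).
\]
Put
\begin{equation}\label{eq:ab}
 a=\frac{\eta}{(\sqrt p+\sqrt q)^2},\qquad b=\frac{1+3(p+q)}{2\eta}.
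\end{equation}
For the three families, the condition $a\geq2b$ is exactly \eqref{eq:intro-region}.

\begin{theorem}\label{thm:onemode}
Let $\cN$ be the channel \eqref{eq:onemode}.
If $a\geq2b$, then
\begin{equation}\label{eq:unconstrained}
 Q(\cN)=\begin{cases}
 \displaystyle\log\frac\eta{|1-\eta|}-g(\nu),&\eta\neq1,\\[8pt]
 \displaystyle\log\frac1{et},&\eta=1.
 \end{cases}
\end{equation}
If $a>2b$, then moreover
\begin{equation}\label{eq:constrained}
 Q(\cN,N)=\Ith(N)\qquad\text{for all }N\geq N_0:=\frac{(b+\frac12)^2}{a-2b}.
\end{equation}
\end{theorem}
\begin{proof}
Take $\Sigma=(N+\frac12)I_2$ with $N>0$, and $\Gamma=\frac12I_2$.
Then
\[
 KC^{-1}K^\T=\bigl(N+\tfrac12+b\bigr)^{-1}I_2.
\]
Since $\Delta=(p-q)\Omega$, the integrand in \eqref{eq:fisher} is a function of $i\Omega$.
On the eigenspace $i\Omega=1$, with $x=(1+s)/2$, it equals
\[
 \Bigl(N+x+\frac{\eta x(1-x)}{p(1-x)+qx}\Bigr)^{-1}.
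\]
On the other eigenspace, $s$ is replaced by $-s$.
So the integral is a multiple $\theta I_2$ of the identity.
The substitution $x=u^2/(1+u^2)$ turns $d\mu$ into $\frac2\pi(1+u^2)^{-1}du$, and gives
\[
 \theta=\frac2\pi\int_0^\infty\frac{p+qu^2}{pN+\bigl(p(N+1)+qN+\eta\bigr)u^2+q(N+1)u^4}\,du.
\]
For positive $c_0,c_1,c_2$ we have the elementary integral
\[
 \frac2\pi\int_0^\infty\frac{p+qu^2}{c_0+c_1u^2+c_2u^4}\,du
 =\frac{p/\sqrt{c_0}+q/\sqrt{c_2}}{\sqrt{c_1+2\sqrt{c_0c_2}}}.
\]
Consequently,
\[
 \theta^{-2}=N(N+1)\left(1+\frac\eta{\bigl(\sqrt{p(N+1)}+\sqrt{qN}\bigr)^2}\right)\geq N(N+1)+aN.
\]
On the other hand, $(N+\frac12+b)^2=N(N+1)+2bN+(b+\frac12)^2$.
Thus \eqref{eq:criterion} holds if $a>2b$ and $N\geq N_0$.

Assume these two inequalities, and let $\rho$ be an $n$-mode state with mean photon number at most $nN$.
Let $\rho'$ be obtained by rotating the phase of every mode by $\pi/2$.
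Since $\cN$ commutes with phase rotations, $\rho$ and $\rho'$ have the same coherent information.
Moreover,
\[
 \overline\Sigma(\rho\otimes\rho')=\tfrac12\bigl(\overline\Sigma(\rho)+\Omega\overline\Sigma(\rho)\Omega^\T\bigr)
 =\tfrac12\bigl(\Tr\overline\Sigma(\rho)\bigr)I_2\leq\bigl(N+\tfrac12\bigr)I_2.
\]
Proposition~\ref{prop:optimal}, applied to $\rho\otimes\rho'$, gives $\Ic(\rho,\cN^{\otimes n})\leq n\Ith(N)$.
Products of thermal states attain this bound, so \eqref{eq:QN} proves \eqref{eq:constrained}.
Letting $N\to\infty$ and using \eqref{eq:Q} and \eqref{eq:limit}, we obtain \eqref{eq:unconstrained} for $a>2b$.

Finally, let $a=2b$.
Subtracting a small $\varepsilon>0$ from both $p$ and $q$ gives a channel $\cN'$ for which the inequality is strict.
Since $\cN$ is $\cN'$ followed by random displacements,
\[
 Q(\cN)\leq Q(\cN')=Q_\HW(K,Y-\varepsilon I_2).
\]
Let $\varepsilon\downarrow0$.
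The matching lower bound is again \eqref{eq:limit}.
\end{proof}

\begin{example}
For random displacements, $a=1/(4t)$ and $2b=1+6t$.
Hence $Q(\cN)=\log(1/(et))$ whenever $24t^2+4t\leq1$, that is, for
\[
 0<t\leq\frac{\sqrt7-1}{12}=0.1371\ldots.
\]
This covers all standard deviations up to $0.37$.
The energy-constrained formula holds for $N\geq1.88$ when $t=0.1$, and for $N\geq0.045$ when $t=0.01$.
\end{example}

\begin{example}
For attenuators and amplifiers, the condition $a\geq2b$ holds on the following ranges, which are rounded inwards:
\[
 \begin{array}{c|cc}
 \nu&\text{attenuator}&\text{amplifier}\\ \hline
 0.01&0.745\leq\eta<1&1<\eta\leq1.763\\
 0.1&0.801\leq\eta<1&1<\eta\leq1.430\\
 1&0.918\leq\eta<1&1<\eta\leq1.107
 \end{array}
\]
For $\eta=0.9$ and $\nu=0.1$, thermal inputs achieve the energy-constrained capacity for every $N\geq0.48$.
\end{example}

Sharma, Wilde, Adhikari and Takeoka \cite{SWAT18} found private rates for the thermal attenuator that exceed the thermal coherent information.
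Theorem~\ref{thm:onemode} turns this into a separation of the two capacities.

\begin{corollary}\label{cor:private}
Let $\cN$ be a thermal attenuator with $\nu>0$ and $a\geq2b$.
Then $P(\cN)>Q(\cN)$.
If $a>2b$, then also $P(\cN,N)>Q(\cN,N)$ for every $N\geq N_0$.
\end{corollary}
\begin{proof}
By \cite[Section~8]{SWAT18}, Gaussian ensembles of displaced thermal states give
\[
 P(\cN,N)\geq\Ith(N)-\Ith(N'),\qquad0<N'<N.
\]
At input photon number $N'\downarrow0$, the numbers in \eqref{eq:Ith} satisfy $N_-=q+O(N')$ and $N_+=pN'/(q+1)+O(N'^2)$.
Since $q>0$,
\begin{equation}\label{eq:negative}
 \Ith(N')=-\frac p{q+1}N'\log\frac1{N'}+O(N').
\end{equation}
Fix a small $N'$ for which this is negative.
The second claim follows from \eqref{eq:constrained}.
The first follows from \eqref{eq:limit} and \eqref{eq:unconstrained} on letting $N\to\infty$.
\end{proof}

\begin{remark}
The expansion \eqref{eq:negative} holds for all the channels \eqref{eq:onemode}.
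None of them is degradable, because a degradable channel has nonnegative coherent information on every input.
For the attenuators in Corollary~\ref{cor:private}, no degradable extension gives a tight upper bound, since its quantum capacity is at least $P(\cN)$.
\end{remark}

\begin{remark}
Both restrictions in Theorem~\ref{thm:onemode} are needed in some form.
Formula \eqref{eq:constrained} fails for small $N$ by \eqref{eq:negative}; better inputs at low energy were given in \cite{NPJ20}.
Formula \eqref{eq:unconstrained} fails near the noise level at which its right side vanishes \cite{MCFGL26,Lin26}, which for random displacements is $t=1/e$.
We have not determined the largest region in which either formula holds.
\end{remark}

\section*{Declaration of generative AI use}

This paper, including its proofs, was produced by an AI system.

\begin{thebibliography}{99}

\bibitem{BBG12}
D.~Bakry, F.~Bolley, and I.~Gentil.
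Dimension dependent hypercontractivity for Gaussian kernels.
\emph{Probab. Theory Related Fields}, 154:845--874, 2012.

\bibitem{BSS03}
I.~Bjelakovi\'c and R.~Siegmund-Schultze.
Quantum Stein's lemma revisited, inequalities for quantum entropies, and a concavity theorem of Lieb.
arXiv:quant-ph/0307170.

\bibitem{Dev05}
I.~Devetak.
The private classical capacity and quantum capacity of a quantum channel.
\emph{IEEE Trans. Inform. Theory}, 51:44--55, 2005.

\bibitem{DS05}
I.~Devetak and P.~W. Shor.
The capacity of a quantum channel for simultaneous transmission of classical and quantum information.
\emph{Comm. Math. Phys.}, 256:287--303, 2005.

\bibitem{FPSU25}
F.~Fagnola, D.~Poletti, E.~Sasso, and V.~Umanit\`a.
The spectral gap of a Gaussian quantum Markovian generator.
\emph{J. Funct. Anal.}, 2025.

\bibitem{FKG21}
M.~Fanizza, F.~Kianvash, and V.~Giovannetti.
Estimating quantum and private capacities of Gaussian channels via degradable extensions.
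\emph{Phys. Rev. Lett.}, 127:210501, 2021.

\bibitem{GKP01}
D.~Gottesman, A.~Kitaev, and J.~Preskill.
Encoding a qubit in an oscillator.
\emph{Phys. Rev. A}, 64:012310, 2001.

\bibitem{HP01}
J.~Harrington and J.~Preskill.
Achievable rates for the Gaussian quantum channel.
\emph{Phys. Rev. A}, 64:062301, 2001.

\bibitem{Hir26}
C.~Hirche.
Quantum estimation, channel orders, and private capacity.
arXiv:2610.03706, 2026.

\bibitem{HRF22}
C.~Hirche, C.~Rouz\'e, and D.~Stilck Fran\c ca.
On contraction coefficients, partial orders and approximation of capacities for quantum channels.
\emph{Quantum}, 6:862, 2022.

\bibitem{Hol12}
A.~S. Holevo.
\emph{Quantum Systems, Channels, Information}.
De Gruyter, Berlin, 2012.

\bibitem{HW01}
A.~S. Holevo and R.~F. Werner.
Evaluating capacities of bosonic Gaussian channels.
\emph{Phys. Rev. A}, 63:032312, 2001. arXiv:quant-ph/9912067.

\bibitem{HuP84}
R.~L. Hudson and K.~R. Parthasarathy.
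Quantum Ito's formula and stochastic evolutions.
\emph{Comm. Math. Phys.}, 93:301--323, 1984.

\bibitem{Lin26}
M.~Lin.
Tighter bounds on the quantum capacity of the additive Gaussian noise channel.
arXiv:2612.04887, 2026.

\bibitem{LWW26}
Z.~Liu, J.~Wan, and J.~Wu.
Entropy contraction and hypercontractivity for Gaussian quantum Markov semigroups.
arXiv:2610.06201, 2026.

\bibitem{MCFGL26}
F.~A. Mele, G.~Catalano, M.~Fanizza, V.~Giovannetti, and L.~Lami.
Bosonic quantum communication beyond the thermal threshold.
arXiv:2607.27449, 2026.

\bibitem{Nev76}
J.~Neveu.
Sur l'esp\'erance conditionnelle par rapport \`a un mouvement brownien.
\emph{Ann. Inst. H. Poincar\'e Sect. B}, 12:105--109, 1976.

\bibitem{NAJ19}
K.~Noh, V.~V. Albert, and L.~Jiang.
Quantum capacity bounds of Gaussian thermal loss channels and achievable rates with Gottesman--Kitaev--Preskill codes.
\emph{IEEE Trans. Inform. Theory}, 65:2563--2582, 2019.

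\bibitem{NPJ20}
K.~Noh, S.~Pirandola, and L.~Jiang.
Enhanced energy-constrained quantum communication over bosonic Gaussian channels.
\emph{Nat. Commun.}, 11:457, 2020.

\bibitem{PLOB17}
S.~Pirandola, R.~Laurenza, C.~Ottaviani, and L.~Banchi.
Fundamental limits of repeaterless quantum communications.
\emph{Nat. Commun.}, 8:15043, 2017.

\bibitem{RMG18}
M.~Rosati, A.~Mari, and V.~Giovannetti.
Narrow bounds for the quantum capacity of thermal attenuators.
\emph{Nat. Commun.}, 9:4339, 2018.

\bibitem{SWAT18}
K.~Sharma, M.~M. Wilde, S.~Adhikari, and M.~Takeoka.
Bounding the energy-constrained quantum and private capacities of phase-insensitive bosonic Gaussian channels.
\emph{New J. Phys.}, 20:063025, 2018. arXiv:1708.07257.

\bibitem{Wat12}
S.~Watanabe.
Private and quantum capacities of more capable and less noisy quantum channels.
\emph{Phys. Rev. A}, 85:012326, 2012.

\bibitem{WQ18}
M.~M. Wilde and H.~Qi.
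Energy-constrained private and quantum capacities of quantum channels.
\emph{IEEE Trans. Inform. Theory}, 64:7802--7827, 2018. arXiv:1609.01997.

\bibitem{Win16}
A.~Winter.
Tight uniform continuity bounds for quantum entropies: conditional entropy, relative entropy distance and energy constraints.
\emph{Comm. Math. Phys.}, 347:291--313, 2016.

\bibitem{WPG07}
M.~M. Wolf, D.~P\'erez-Garc\'ia, and G.~Giedke.
Quantum capacities of bosonic channels.
\emph{Phys. Rev. Lett.}, 98:130501, 2007.

\bibitem{ZW26}
C.~Zhu and X.~Wang.
Quantum incapacity from observable shadows.
arXiv:2607.24693, 2026.

\end{thebibliography}

\end{document}
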